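\documentclass[10pt]{amsart}
\usepackage[letterpaper,top=3.25cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{microtype}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincoro}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
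\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\av}{\mathcal{A}}

\title{Ricci flows on manifolds collapsed to a point or a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
We determine the long-time behaviour of the Ricci flow on closed manifolds of any dimension that are collapsed with bounded curvature to a point or a circle. No symmetry is assumed. The flow is immortal and type III, it is asymptotic to a single locally homogeneous flow, and its blowdowns converge to a solvsoliton determined by the fundamental group. The main step is a nonlinear stability theorem for all homogeneous Ricci flows on compact quotients of completely solvable groups, including groups that carry no soliton.
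\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a solution of the Ricci flow equation
\begin{equation}\label{equ:RF}
\frac{\partial g}{\partial t}=-2\ric_g,\qquad g(0)=g_0,
\end{equation}
on a closed manifold $M$. It is \emph{immortal} if it is defined for all $t\ge0$, and \emph{type III} if in addition $|\Rm|\le C/t$. Such flows often collapse, and then they cannot converge on $M$. Hamilton--Isenberg \cite{HI93} proposed \emph{quasi-convergence} as a substitute: the flow should approach a locally homogeneous flow, which itself keeps collapsing.

Quasi-convergence was first established for certain $\mathsf{T}^2$-symmetric metrics on three-dimensional Sol manifolds \cite{HI93,Kno00}. Lott--\v{S}e\v{s}um treated general locally $\mathsf{T}^2$-invariant metrics on torus bundles over $S^1$ \cite{LS14}. Lott has recently determined the long-time limits of all immortal flows on flat, Nil and Sol three-manifolds, using the structure theory of three-dimensional Ricci flow \cite{Lot26}. In higher dimensions, Knopf proved the stability of certain collapsing solutions among locally $\RR^N$-invariant metrics \cite{Kno09}. Gindi--Streets \cite{GS23} and Wood \cite{Woo26} studied invariant flows on bundles over $S^1$ with nilpotent fibres, and Wood showed that these are immortal, are type III, and subconverge to solvsolitons. Without symmetry, Guzhvina's thesis \cite{Guz08} obtains long-time existence for almost flat metrics, together with the decay of $|\Rm|\diam^2$.

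This leaves open whether quasi-convergence holds in higher dimensions when the initial metric has no symmetry. We answer this for manifolds collapsed to a point or a circle. The models are the \emph{infrasolvmanifolds} $\Gamma\backslash\sS$, where $\sS$ is a simply-connected completely solvable Lie group. A metric on $\Gamma\backslash\sS$ is called \emph{homogeneous} if it lifts to a left-invariant metric on $\sS$ (see subsection \ref{subsec:infrasolv}).

\begin{definition}\label{def:qc}
A Ricci flow $g(t)$ on $M=\Gamma\backslash\sS$ \textnormal{quasi-converges} if it is immortal and there are a homogeneous Ricci flow $g_\infty(t)$, defined for large $t$, diffeomorphisms $\varphi_t$ of $M$, and constants $\kappa,C_k>0$ such that, for large $t$,
\[
t^{k/2}\,\big|\nabla^k\big(\varphi_t^*g(t)-g_\infty(t)\big)\big|\le C_k\,t^{-\kappa},\qquad k=0,1,2,\dots
\]
Here norms and covariant derivatives are those of $g_\infty(t)$.
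\end{definition}

In our first theorem, a point counts as a circle of length zero.

\begin{maintheorem}\label{thm:A}
Given $n$ and $\ell_0\ge0$, there is $\varepsilon>0$ with the following property. Let $(M^n,g_0)$ be a closed manifold with $|\sec|\le1$ whose Gromov--Hausdorff distance from a circle of length at most $\ell_0$ is less than $\varepsilon$. Then $M$ is an infrasolvmanifold $\Gamma\backslash\sS$, and the Ricci flow starting at $g_0$ quasi-converges. It satisfies
\[
|\Rm_{g(t)}|\le\frac Ct,\qquad \diam(M,g(t))\le C\sqrt{1+t}.
\]
As $t\to\infty$, the lifts of $t^{-1}g(t)$ to the universal cover converge in the smooth pointed Cheeger--Gromov topology, for any choice of base points, to a solvsoliton that depends only on $\pi_1(M)$.
\end{maintheorem}

Taking $\ell_0=0$, the theorem applies to all almost flat metrics, with a pinching constant that depends only on the dimension. When $\ell_0>0$, the initial metric need not be close to any locally homogeneous metric.

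Theorem \ref{thm:A} rests on a stability theorem, in which $\sS$ modulo its nilradical may have any dimension. Flat metrics are stable by Guenther--Isenberg--Knopf \cite{GIK02}, who also began the study of stability for collapsing homogeneous solutions \cite{GIK06}. Williams--Wu proved dynamical stability of certain solvsolitons under decaying perturbations of the simply-connected space \cite{WW16}. Perturbations that come from a compact quotient do not decay. Moreover, most of our background flows are not self-similar, and the group $\sS$ may carry no soliton at all.

\begin{maintheorem}\label{thm:B}
Let $\bar g(t)$ be any homogeneous Ricci flow on a closed infrasolvmanifold $M=\Gamma\backslash\sS$. There are $\varepsilon_0,\theta,C>0$ such that the following holds. If $g_0$ is a smooth metric on $M$ with $\varepsilon:=\sup|g_0-\bar g(0)|\le\varepsilon_0$, then its Ricci flow $g(t)$ satisfies all conclusions of Theorem \ref{thm:A}. Furthermore, there are diffeomorphisms $\psi_t$ with
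\[
\sup_M|\psi_t^*g(t)-\bar g(t)|_{\bar g(t)}\le C\varepsilon^\theta\qquad\text{for all }t\ge0.
\]
\end{maintheorem}

The constant $\varepsilon_0$ depends only on the dimension and on a few geometric bounds for $\bar g(0)$; see Definition \ref{def:controlled}. This uniformity is what allows us to deduce Theorem \ref{thm:A}.

To prove Theorem \ref{thm:B}, we work with the normalised flow
\begin{equation}\label{equ:NRF}
\frac{\partial g}{\partial\tau}=-2\ric_g-g.
\end{equation}
If $g(\tau)$ solves \eqref{equ:NRF}, then $(1+t)\,g(\log(1+t))$ solves \eqref{equ:RF}. At each integer time we replace the homogeneous background by the mean of the evolving metric, so the background is a homogeneous flow with small jumps. We control it using Lauret's bracket flow \cite{Lau11a,Lau13} and a monotone quantity that Lauret found for nilpotent groups. It spends only a bounded amount of time away from the set of solitons. At the remaining large times, the linearised operator has a uniform spectral gap on tensors of mean zero. This gap comes from the concavity of scalar curvature on the space of left-invariant metrics, together with the collapse of the nilradical. The perturbation therefore decays, which in turn makes the jumps summable.

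For Theorem \ref{thm:A}, we approximate the initial metric by an invariant one \cite{CFG92}. Wood's curvature estimate and the Gindi--Streets functional then bring the flow into the range of Theorem \ref{thm:B} in bounded time. One consequence is a dichotomy for type III flows on arbitrary closed manifolds.

\begin{maincoro}\label{coro:C}
Let $g(t)$ be a type III Ricci flow on a closed manifold $M$. Then either $\diam(M,g(t))\ge c\sqrt t$ for some $c>0$ and all $t$, or $M$ is an infranilmanifold, the flow quasi-converges, and $\diam(M,g(t))=O(t^{1/2-\delta})$ for some $\delta>0$.
\end{maincoro}

We make no claim about arbitrary initial metrics on these manifolds, and we do not know whether $\varepsilon$ in Theorem \ref{thm:A} can be chosen independently of $\ell_0$.

\begin{example}
Let $M$ be the $\mathsf{T}^4$-bundle over $S^1$ with monodromy
\[
P=\begin{pmatrix}H&H\\0&H\end{pmatrix},\qquad H=\begin{pmatrix}2&1\\1&1\end{pmatrix}.
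\]
Then $\sS=\RR\ltimes_{\log P}\RR^4$. Since $\log P$ is not semisimple, $\sS$ carries no solvsoliton \cite[Thm.~4.8]{Lau11b}. Nevertheless, all flows near a homogeneous one quasi-converge. Their blowdown limit lives on a different group, namely $\RR\ltimes\RR^4$ with $\RR$ acting through $\operatorname{diag}(1,1,-1,-1)$.
\end{example}

\section{Preliminaries}

\subsection{Infrasolvmanifolds}\label{subsec:infrasolv}
A Lie algebra $\fs$ is \emph{completely solvable} if it is solvable and every $\ad X$ has real eigenvalues. Its Killing form $B$ is then the sum of the squares of the roots. Hence $B\ge0$, and $\ker B$ is the nilradical $\fn\supset[\fs,\fs]$.

Let $\sS$ be the corresponding simply-connected group, with nilradical $\sN$, and let $\sK\subset\Aut(\sS)$ be compact. Let $\Gamma\subset\sS\rtimes\sK$ be a discrete subgroup acting freely and cocompactly on $\sS$, and put $M=\Gamma\backslash\sS$. We always take $\sK$ to be the closure of the projection $\gamma\mapsto k_\gamma$ of $\Gamma$. By Wilking \cite{Wil00}, every infrasolvmanifold in the usual sense is diffeomorphic to such a quotient, and $\sS$ is determined by the abstract group $\Gamma$. The homogeneous metrics on $M$ are the $\sK$-invariant inner products on $\fs$.

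Since $\sS\rtimes\sK$ has a lattice, $\sS$ is unimodular. The group $\Gamma_\sN=\Gamma\cap\sN$ is a lattice in $\sN$. Indeed, the identity component $\mathsf T$ of $\sK$ is a torus by Auslander's theorem \cite[Thm.~8.24]{Rag72}. A nonzero element of its Lie algebra contributes non-real eigenvalues, so the nilradical of $\sS\rtimes\mathsf T$ is $\sN$. Mostow's theorem \cite[Thm.~3.3]{Rag72} now applies to $\Gamma\cap(\sS\rtimes\mathsf T)$. We call the compact nilmanifolds $\Gamma_\sN\backslash\sN x$, for $x\in\sS$, the \emph{leaves}.

In a left-invariant frame, a symmetric $2$-tensor on $M$ is a map $h:\sS\to\Sym^2\fs^*$ with $h(\gamma x)=k_\gamma\cdot h(x)$. Differentiation along left-invariant vector fields defines a flat connection $D$, and its parallel tensors are the $\sK$-invariant constants. Integrals over $M$ are taken with respect to the probability measure induced by Haar measure. A homogeneous metric then gives an $L^2$ inner product $(\cdot,\cdot)$ and a norm $\|\cdot\|$. We use two averaging operators,
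\[
\av h=\int_M\int_\sK k\cdot h\;dk,\qquad \Pi h(x)=\int_{\Gamma_\sN\backslash\sN}h(\mathsf nx)\,d\mathsf n .
\]
For every homogeneous metric, $\av$ is the orthogonal projection onto the $D$-parallel tensors. The operator $\Pi$ commutes with $D$, and $\Pi h$ is a tensor on $M$ that is constant on each coset $\sN x=x\sN$. Fubini's theorem on $\Gamma_\sN\backslash\sS\to\sN\backslash\sS$ gives $\int_M\Pi f=\int_Mf$ for functions $f$ on $M$.

Write $\mu\in\Lambda^2(\RR^n)^*\otimes\RR^n$ for the Lie bracket of $\fs$ in an orthonormal basis.

\begin{definition}\label{def:controlled}
A homogeneous metric on $M$ is $\Lambda$-\textnormal{controlled} if
\begin{enumerate}[(i)]
\item $|\mu|\le\Lambda$, and $M$ and all leaves have diameter at most $\Lambda$;
\item $B(X,X)\ge\Lambda^{-1}|X|^2$ for all $X\in\fn^\perp$;
\item $\|h-\av h\|\le\Lambda\|Dh\|$ for all symmetric $2$-tensors $h$ on $M$.
\end{enumerate}
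\end{definition}

Since $M$ is compact, every homogeneous metric is $\Lambda$-controlled for some $\Lambda$. Under (i), the leaves have bounded curvature and diameter, so they satisfy a uniform Poincar\'e inequality \cite{LY80}. Thus, with $C=C(n,\Lambda)$,
\begin{equation}\label{equ:leaf}
\|h-\Pi h\|\le C\|D_\fn h\|,
\end{equation}
where $D_\fn h$ is the restriction of $Dh$ to directions in $\fn$.

\subsection{The bracket flow and solvsolitons}
Let $\mathcal P$ be the symmetric space of inner products on $\fs$, with metric $|k|_g^2=\tr(g^{-1}k)^2$ and distance $d$. The homogeneous metrics form a totally geodesic subspace $\mathcal P^\sK$. Set
\[
Q=\Ric+\tfrac12\Id .
\]
Along a left-invariant solution of \eqref{equ:NRF}, a frame evolving by $e_i'=Qe_i$ stays orthonormal; this is parallel transport in $\mathcal P$. In this frame, the bracket solves the \emph{normalised bracket flow} \cite{Lau13}
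\begin{equation}\label{equ:BF}
\mu'=\delta_\mu(Q),\qquad \delta_\mu(\alpha):=\mu(\alpha\cdot,\cdot)+\mu(\cdot,\alpha\cdot)-\alpha\mu(\cdot,\cdot).
\end{equation}
We also write $B$ for the Killing form regarded as an endomorphism. For unimodular brackets, the Ricci endomorphism and scalar curvature are
\begin{equation}\label{equ:Ric}
\Ric=M_\mu-\tfrac12B,\qquad \langle M_\mu,\alpha\rangle=-\tfrac14\langle\delta_\mu(\alpha),\mu\rangle,\qquad R=-\tfrac14|\mu|^2-\tfrac12\tr B .
\end{equation}
Let $\mathcal V$ be the set of unimodular completely solvable brackets on $\RR^n$. It is closed. The fixed points of \eqref{equ:BF} in $\mathcal V$ form the set
\[
\mathcal S=\{\mu\in\mathcal V:\delta_\mu(Q)=0\}
\]
of solvsolitons with constant $-\frac12$. It includes the abelian bracket.

\begin{lemma}\label{lemma:soliton}
If $\mu\in\mathcal S$, then $Q+2B$ is positive definite and $\ad(Bv)$ is symmetric for every $v$.
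\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the orthogonal complement of the nilradical of $\mu$. By Lauret's structure theorem \cite[Prop.~4.3, Thm.~4.8]{Lau11b}, the following hold. The subspace $\mathfrak a$ is abelian. For $X\in\mathfrak a$, the operator $\ad X$ is normal and its symmetric part has square norm $\frac12|X|^2$. Finally, $Q$ vanishes on $\mathfrak a$ and restricts to the nilsoliton derivation on the nilradical. This derivation is positive definite \cite[Thm.~4.14]{Heb98}.

A normal operator with real eigenvalues is symmetric. Hence $\ad X$ is symmetric for $X\in\mathfrak a$, and $2B$ is the orthogonal projection onto $\mathfrak a$. Both claims follow.
\end{proof}

\subsection{The Ricci--DeTurck flow}
Let $\bar g(\tau)$ be a solution of \eqref{equ:NRF}. The Ricci--DeTurck flow with background $\bar g$ is
\[
\partial_\tau g=-2\ric_g-g+\mathcal L_Wg,\qquad W=\tr_g(\nabla^g-\nabla^{\bar g}).
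\]
Its solutions are pullbacks of solutions of \eqref{equ:NRF} by diffeomorphisms. In what follows, $\nabla$, $Q$ and all norms refer to $\bar g(\tau)$. Put $h=g-\bar g$, and let
\[
\dot h=\partial_\tau h+h(Q\cdot,\cdot)+h(\cdot,Q\cdot),
\]
so that $\partial_\tau|h|^2=2\langle\dot h,h\rangle$. When $|h|\le\frac12$ and the curvature of $\bar g$ is bounded, the equation has the form \cite{Shi89}
\begin{equation}\label{equ:RDT}
\dot h=-\mathcal Lh+\mathcal E,\qquad \mathcal L=\nabla^*\nabla-2\mathring R,\qquad
\mathcal E=\nabla_a\big((g^{ab}-\bar g^{ab})\nabla_bh\big)+O(|\nabla h|^2+|h|^2).
\end{equation}
Here $\mathring R$ is the action of the curvature on symmetric $2$-tensors, with $\mathring R\bar g=\ric_{\bar g}$.

We use the standard short-time estimates \cite{Sim02}, \cite[App.~A]{BK22}. They follow from the maximum principle and do not involve the injectivity radius.

\begin{prop}\label{prop:short}
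Let $\bar g(\tau)$, $\tau\in[0,2]$, solve \eqref{equ:NRF} on a closed $n$-manifold, with $|\nabla^k\Rm|\le A_k$ for all $k$. There are $\sigma_0,C_k>0$, depending only on $n$ and the sequence $(A_k)$, with the following property. If $h(0)$ is smooth and $m=\sup|h(0)|\le\sigma_0$, then the Ricci--DeTurck flow exists on $[0,2]$ and
\[
|\nabla^kh(\tau)|\le C_k\,\tau^{-k/2}\,m .
\]
\end{prop}

\section{Homogeneous flows with jumps}

This section concerns the background metrics used in the proof of Theorem \ref{thm:B}. We begin with two properties of the homogeneous flow on $\mathcal V$. Both depend on the sign $B\ge0$.

\subsection{Monotonicity and convexity}
For nilpotent brackets, the following quantity is $R+|\Ric|^2+n/4$, and its monotonicity is due to Lauret \cite{Lau11a,Lau13}; see also \cite[Lem.~5.5]{Woo26}.

\begin{lemma}\label{lemma:monotone}
Along \eqref{equ:BF} in $\mathcal V$,
\[
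\frac{d}{d\tau}|Q|^2=-|\delta_\mu(Q)|^2-2\tr(QBQ)\le-|\delta_\mu(Q)|^2 .
\]
Moreover, $|\mu|^2\le2n+4\sqrt n\,|Q|$ on $\mathcal V$.
\end{lemma}

\begin{proof}
If $\alpha$ is symmetric, then so is the operator $\mu\mapsto\delta_\mu(\alpha)$. Hence \eqref{equ:Ric} gives $\langle M_\mu',\alpha\rangle=-\frac12\langle\delta_\mu(\alpha),\delta_\mu(Q)\rangle$. The Killing form is fixed and the frame evolves by $Q$, so $B'=QB+BQ$. The first claim follows from $\frac{d}{d\tau}|Q|^2=2\langle M_\mu',Q\rangle-\langle B',Q\rangle$. The second follows from $\tr Q=R+\frac n2\le-\frac14|\mu|^2+\frac n2$.
\end{proof}

In particular, solutions of \eqref{equ:BF} in $\mathcal V$ are bounded and exist for all positive time. Let $\Phi_\tau$ denote the corresponding semiflow on $\mathcal P$.

\begin{lemma}\label{lemma:convex}
The scalar curvature is geodesically concave on $\mathcal P$, and $\Phi_\tau$ does not increase distances. Furthermore, for every left-invariant metric and every left-invariant symmetric $2$-tensor $k$ on $\sS$,
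\begin{equation}\label{equ:q}
q(k):=|\nabla k|^2-2\langle\mathring Rk,k\rangle\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Along the geodesic $g_s=g(e^{sk}\cdot,\cdot)$, in an orthonormal eigenbasis of $k$, we have
\[
R(s)=-\frac14\sum_{i,j,l}(\mu_{ij}^l)^2e^{s(k_l-k_i-k_j)}-\frac12\sum_iB_{ii}\,e^{-sk_i}.
\]
This function is concave.

By unimodularity, left-invariant vector fields are divergence free. Hence $R'(s)=-\tr(\Ric_s k)$, so the gradient of $R$ on $\mathcal P$ is $-\ric$. The vector field $g\mapsto g$ on $\mathcal P$ is parallel. Therefore the linearisation of \eqref{equ:NRF}, in a parallel frame, is
\begin{equation}\label{equ:H}
\dot k=-H_\mu k,\qquad H_\mu=-2\operatorname{Hess}R\ge0 .
\end{equation}
It follows that $\Phi_\tau$ does not increase the lengths of curves.

Finally, $\tr k$ and $|k|$ are constant functions on $\sS$. The first variation of the Ricci tensor \cite[Thm.~1.174]{Bes87} thus gives, pointwise,
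\[
\langle\ric',k\rangle=\tfrac12q(k)+\tr(\Ric k^2)-|\operatorname{div}k|^2 .
\]
Since $R''(0)=-\langle\ric',k\rangle+\tr(\Ric k^2)$, we obtain $q(k)=-2R''(0)+2|\operatorname{div}k|^2\ge0$.
\end{proof}

\subsection{Metric estimates}

\begin{definition}
Let $\bar g_0$ be a homogeneous metric. A \textnormal{broken solution} starting at $\bar g_0$ is a curve $\bar g:[0,T)\to\mathcal P^\sK$ that solves \eqref{equ:NRF} on each interval $[j,j+1)\cap[0,T)$, $j\in\ZZ$, and whose jumps
\[
\varepsilon_j=d\big(\bar g(j^-),\bar g(j)\big),\qquad \bar g(0^-):=\bar g_0,
\]
satisfy $\sum_j\varepsilon_j\le1$.
\end{definition}

We carry the frame across each jump by parallel transport along the geodesic in $\mathcal P^\sK$. This defines $\mu(\tau)$ for all $\tau$.

\begin{prop}\label{prop:broken}
Let $\bar g$ be a broken solution starting at a $\Lambda$-controlled metric $\bar g_0$. There are $C,\delta>0$, depending only on $n$ and $\Lambda$, such that:
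\begin{enumerate}[(a)]
\item $|\mu(\tau)|\le C$;
\item if $E:\mathcal V\to\RR$ is continuous and $E<0$ on $\mathcal S\cap\{|\mu|\le C\}$, then the set $\{\tau:E(\mu(\tau))\ge0\}$ has measure bounded in terms of $n$, $\Lambda$ and $E$;
\item $\bar g(\tau)\le C\bar g_0$ on $\fs$, and $\bar g(\tau)\le Ce^{-2\delta\tau}\bar g_0$ on $\fn$;
\item $B(X,X)\ge C^{-1}|X|^2_{\bar g(\tau)}$ whenever $X$ is $\bar g(\tau)$-orthogonal to $\fn$.
\end{enumerate}
\end{prop}

\begin{proof}
A jump changes $Q$ by at most $C\varepsilon_j|\mu|^2\le C\varepsilon_j(1+|Q|)$. So it multiplies $1+|Q|^2$ by at most $1+C\varepsilon_j$. Lemma \ref{lemma:monotone} now gives (a), and also
\[
\int_0^T|\delta_\mu(Q)|^2\,d\tau\le C .
\]
The integrand has a positive lower bound on the compact set $\{\mu\in\mathcal V:|\mu|\le C,\ E\ge0\}$. This proves (b).

By Lemma \ref{lemma:soliton} and compactness, there is $\delta>0$ with $Q+2B\ge2\delta$ on $\mathcal S\cap\{|\mu|\le C\}$. By (b), we have $Q+2B\ge\delta$ outside a set of times $\mathcal B_0$ of bounded measure. Fix $v\in\fs$ and let $y=\bar g(\tau)(v,v)$. The number $B(v,v)$ does not depend on $\tau$. Between jumps,
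\[
y'=-2\bar g(Qv,v)\le(-2\delta+C\mathbf 1_{\mathcal B_0})\,y+4B(v,v),
\]
and a jump multiplies $y$ by at most $e^{\varepsilon_j}$. Gr\"onwall's inequality yields
\[
y(\tau)\le C\big(e^{-2\delta\tau}\bar g_0(v,v)+B(v,v)\big).
\]
Since $B\le C\bar g_0$ and $B$ vanishes on $\fn$, this proves (c).

For (d), let $X_0\in X+\fn$ be $\bar g_0$-orthogonal to $\fn$. Then
\[
|X|^2_{\bar g(\tau)}\le|X_0|^2_{\bar g(\tau)}\le C|X_0|^2_{\bar g_0}\le C\Lambda B(X_0,X_0)=C\Lambda B(X,X).\qedhere
\]
\end{proof}

\subsection{Convergence and shadowing}
We use two known results. B\"ohm--Lafuente prove that on a non-abelian simply-connected solvable group of real type, every left-invariant Ricci flow, rescaled to have scalar curvature $-1$, converges in the Cheeger--Gromov topology to a solvsoliton that does not depend on the initial metric \cite{BL19}. Completely solvable groups are of real type. Alekseevskii proves that isometric simply-connected completely solvable groups have isometrically isomorphic Lie algebras \cite{Ale71}; see also \cite{GW88}.

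\begin{prop}\label{prop:shadow}
Let $\bar g$ be a broken solution on $[0,\infty)$ with $\varepsilon_j=O(e^{-cj})$ for some $c>0$.
\begin{enumerate}[(a)]
\item Modulo $\mathsf O(n)$, the brackets $\mu(\tau)$ converge to some $\mu_\infty\in\mathcal S$ that depends only on $\sS$.
\item There are $\kappa>0$ and a homogeneous solution $g_\infty(\tau)$ of \eqref{equ:NRF}, defined for large $\tau$, with $d(\bar g(\tau),g_\infty(\tau))=O(e^{-\kappa\tau})$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Part (a).} We may assume that $\sS$ is not abelian. First consider a solution without jumps. By Lemma \ref{lemma:monotone}, its brackets accumulate only on $\mathcal S$. Its scalar curvature is negative and satisfies $R'=R+2|\Ric|^2\le R+CR^2$, so it stays away from zero.

Convergence of brackets in $\mathcal V$ implies smooth convergence of the metrics in exponential coordinates. Hence every accumulation point is homothetic to the B\"ohm--Lafuente limit. The scale is fixed by the identity $R+2|\Ric|^2=0$, which holds on $\mathcal S$. By Alekseevskii's theorem, the accumulation points lie in one orbit $\mathsf O(n)\cdot\mu_\infty$, and this orbit depends only on $\sS$.

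For a broken solution, Lemma \ref{lemma:convex} gives
\begin{equation}\label{equ:tail}
d\big(\bar g(\tau),\Phi_{\tau-j}\,\bar g(j)\big)\le\sum_{i>j}\varepsilon_i\qquad\text{for }\tau\ge j .
\end{equation}
Letting $\tau\to\infty$ and then $j\to\infty$ proves (a).

\textbf{Part (b).} In our frames, $\sK$ acts by fixed orthogonal matrices. So the tangent spaces of $\mathcal P^\sK$ along $\bar g$ are identified with one Euclidean space $V$. Let $H_j$ be the restriction to $V$ of the operator $H_{\mu(j)}$ from \eqref{equ:H}. By (a), we have $\mu'=\delta_\mu(Q)\to0$. Hence $H_{j+1}-H_j\to0$, and the differential of $\Phi_1$ at $\bar g(j)$ is $e^{-H_j}+o(1)$.

Choose $\kappa\in(0,c)$ so that the spectrum of $H_{\mu_\infty}$ lies in $\{0\}\cup[3\kappa,\infty)$. The eigenvalues of $H_j$ accumulate only on this spectrum. Let $E_j$ be the spectral projection of $H_j$ for the eigenvalues below $\kappa$. Then $E_{j+1}-E_j\to0$. After conjugating by orthogonal maps $O_j$ of $V$ with $O_{j+1}-O_j\to0$, we may assume that $E_j=E$ for all large $j$.

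Use normal coordinates at $\bar g(j)$ and $\bar g(j+1)$. In these coordinates $\Phi_1$ has uniformly bounded second derivatives near the origin, because $\mu$ is bounded. So it takes the form
\[
\xi\longmapsto(E+A_j)\xi+f_j(\xi),\qquad A_j=e^{-H_j}(\Id-E),
\]
where $A_j$ has operator norm at most $e^{-2\kappa}$, $|f_j(0)|=O(e^{-cj})$, and the Lipschitz constant of $f_j$ on $\{|\xi|\le e^{-\kappa j}\}$ tends to zero. For large $j_0$, the map
\[
(\xi_j)_{j\ge j_0}\longmapsto\Big(\sum_{j_0\le i<j}A_{j-1}\cdots A_{i+1}(\Id-E)f_i(\xi_i)-\sum_{i\ge j}Ef_i(\xi_i)\Big)_{j\ge j_0}
\]
is therefore a contraction of the unit ball for the norm $\sup_je^{\kappa j}|\xi_j|$. Its fixed point is an orbit of $\Phi_1$ in $\mathcal P^\sK$, and this orbit defines $g_\infty$. Lemma \ref{lemma:convex} extends the estimate to non-integer times.
\end{proof}

\section{Stability}

We now prove Theorem \ref{thm:B}. Throughout this section, $\bar g_0$ is $\Lambda$-controlled, and the positive constants $C$ and $c$ depend only on $n$ and $\Lambda$.

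\subsection{The spectral gap}

\begin{prop}\label{prop:gap}
Let $\bar g(\tau)$ be a broken solution starting at $\bar g_0$. There is a set of times $\mathcal B$, of measure at most $C$, such that
\[
(\mathcal Lh,h)\ge c\|h\|^2\qquad\text{whenever }\tau\notin\mathcal B\text{ and }\av h=0 .
\]
Whether $\tau$ belongs to $\mathcal B$ depends only on $\tau$, $\mu(\tau)$, $n$ and $\Lambda$.
\end{prop}

\begin{proof}
First we transfer the Poincar\'e inequalities to $\bar g(\tau)$. Write $\bar g(\tau)=\bar g_0(\Psi\cdot,\Psi\cdot)$ with $\Psi$ symmetric and positive. Then $\Psi$ commutes with $\sK$. The map $h\mapsto h(\Psi^{-1}\cdot,\Psi^{-1}\cdot)$ is a pointwise isometry from the $\bar g(\tau)$-norm to the $\bar g_0$-norm, and it commutes with $D$, $\av$ and $\Pi$. So only the norm of the direction of differentiation changes. By Definition \ref{def:controlled}(iii), \eqref{equ:leaf} and Proposition \ref{prop:broken}(c),
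\begin{equation}\label{equ:poincare}
\|h\|\le C\|Dh\|,\qquad \|h-\Pi h\|\le Ce^{-\delta\tau}\|D_\fn h\|,
\end{equation}
with norms taken in $\bar g(\tau)$.

Let $\{e_i\}$ be an orthonormal basis adapted to $\fs=\fn^\perp\oplus\fn$. Write $\nabla_{e_i}=D_i+\Theta_i$. The operators $\Theta_i$ are of order zero, have constant coefficients, and are bounded by $C$. For left-invariant $k$ we have $\nabla k=\Theta k$. Thus, by \eqref{equ:q},
\begin{align}
(\mathcal Lh,h)&=\|Dh\|^2+2\int_M\sum_i\langle D_ih,\Theta_ih\rangle+\int_Mq(h(x))\notag\\
&\ge\|Dh\|^2+2\int_M\sum_i\langle D_ih,\Theta_ih\rangle.\label{equ:cross}
\end{align}
Both $\fn$ and $\fn^\perp$ are $\sK$-invariant, so the corresponding partial sums are functions on $M$. We estimate them separately.

Suppose that $e_i\in\fn$. Then $\Pi D_ih=D_i\Pi h=0$. Since $\Theta_i\Pi h$ is constant on the leaves, the function $\langle D_ih,\Theta_i\Pi h\rangle$ has mean zero on each leaf. Hence, by \eqref{equ:poincare},
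\[
\Big|\int_M\sum_{e_i\in\fn}\langle D_ih,\Theta_ih\rangle\Big|\le C\|D_\fn h\|\,\|h-\Pi h\|\le Ce^{-\delta\tau}\|Dh\|^2 .
\]

Suppose that $e_i\in\fn^\perp$. Then $e_i$ is orthogonal to $[\fs,\fs]$, so by Koszul's formula $\Theta_i$ is induced by the skew-symmetric part of $\ad e_i$. By Proposition \ref{prop:broken}(d), we can write $e_i=Bv$ with $|v|\le C$. Therefore
\[
|\Theta_i|\le C\,\eta(\mu),\qquad \eta(\mu):=\max_{|v|=1}\big|(\ad Bv)^{\mathrm{skew}}\big| .
\]
The function $\eta$ is continuous on $\mathcal V$, and it vanishes on $\mathcal S$ by Lemma \ref{lemma:soliton}.

Substituting both estimates into \eqref{equ:cross} and using \eqref{equ:poincare}, we get
\[
(\mathcal Lh,h)\ge\big(1-C\eta(\mu)-Ce^{-\delta\tau}\big)\|Dh\|^2 .
\]
Let $\mathcal B$ be the set of times at which $C\eta(\mu)\ge\frac14$ or $Ce^{-\delta\tau}\ge\frac14$. Its measure is bounded by Proposition \ref{prop:broken}(b). Outside $\mathcal B$, we have $(\mathcal Lh,h)\ge\frac12\|Dh\|^2\ge c\|h\|^2$.
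\end{proof}

\subsection{Decay of the perturbation}

\begin{theorem}[Theorem \ref{thm:B}]\label{thm:precise-B}
The constants $\varepsilon_0$, $\theta$ and $C$ in Theorem \ref{thm:B} exist, and they can be chosen to depend only on $n$ and $\Lambda$ when $\bar g(0)=\bar g_0$ is $\Lambda$-controlled.
\end{theorem}

\begin{proof}
We work with \eqref{equ:NRF}. We construct metrics $g(\tau)$ and a broken solution $\bar g(\tau)$ inductively, starting from $g(0)=g_0$. Given $g(j)$, set
\[
\bar g(j)=\av g(j),\qquad \bar g(\tau)=\Phi_{\tau-j}\,\bar g(j)\quad\text{for }\tau\in[j,j+1).
\]
On $[j,j+1]$, let $g(\tau)$ be the Ricci--DeTurck flow with this background. Then $g(\tau)$ is a pullback of the solution of \eqref{equ:NRF} starting at $g_0$. Put $h=g-\bar g$ and
\[
a_j=\|h(j)\|,\qquad m_j=\sup|h(j)| .
\]
Note that $\av h(j)=0$, and that $a_0,m_0,\varepsilon_0'\le C\varepsilon$, where $\varepsilon_0'=d(\bar g_0,\bar g(0))$ is the initial jump.

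Let $\sigma>0$ be a small constant, to be fixed in terms of $n$ and $\Lambda$. Suppose that $m_i\le\sigma$ for all $i\le j$, and that the jumps up to time $j$ have sum at most $1$. By Proposition \ref{prop:broken}, the background has bounded diameter, and its curvature has bounded covariant derivatives of all orders. By Proposition \ref{prop:short}, the flow exists on $[j,j+1]$ and satisfies $|h|\le C\sigma$ there. Also $|\nabla h|\le C$ at time $(j+1)^-$.

\emph{Step 1: the energy estimate.} Let $k$ be a tensor with $|k|\le C\sigma$. Integrating by parts in \eqref{equ:RDT} gives
\begin{equation}\label{equ:error}
|(\mathcal E,k)|\le C\sigma\big(\|\nabla h\|\,\|\nabla k\|+\|\nabla h\|^2+\|h\|^2\big).
\end{equation}
We have $(\mathcal Lh,h)\ge\|\nabla h\|^2-C\|h\|^2$, and our measure does not depend on $\tau$. Taking $k=h$ and $\sigma$ small, we obtain
\begin{equation}\label{equ:energy}
\sup_{[j,j+1)}\|h\|^2+\int_j^{j+1}\|\nabla h\|^2\,d\tau\le Ca_j^2 .
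\end{equation}

\emph{Step 2: the part of mean zero.} Put $h^\circ=h-\av h$. The operator $\mathcal L$ is self-adjoint and preserves $D$-parallel tensors, so it commutes with $\av$. The derivative $h\mapsto\dot h$ also commutes with $\av$, because $Q$ is constant and $\sK$-equivariant. Moreover, $|h^\circ|\le C\sigma$ and $\|\nabla h^\circ\|\le\|\nabla h\|+C\|h\|$. Proposition \ref{prop:gap} and \eqref{equ:error} give
\[
\frac{d}{d\tau}\|h^\circ\|^2=-2(\mathcal Lh^\circ,h^\circ)+2(\mathcal E,h^\circ)
\le(-2c+C\mathbf 1_{\mathcal B})\|h^\circ\|^2+C\sigma\big(\|\nabla h\|^2+\|h\|^2\big).
\]
Let $b_j$ be the measure of $\mathcal B\cap[j,j+1)$. By \eqref{equ:energy},
\[
\|h^\circ((j+1)^-)\|^2\le e^{Cb_j}\big(e^{-2c}+C\sigma\big)\,a_j^2 .
\]
The tensor on the left is $h(j+1)$. The jump of the background changes its norm by a factor of at most $1+C\sigma$. We now fix $\sigma$ so small that
\[
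a_{j+1}\le e^{-c/2+Cb_j}\,a_j .
\]
The same inequality holds at all earlier steps, and $\sum_ib_i\le C$. Therefore
\begin{equation}\label{equ:L2}
a_i\le C\varepsilon\,e^{-ci/2}\qquad\text{for }i\le j+1 .
\end{equation}

\emph{Step 3: the supremum.} Let $m=\sup|h((j+1)^-)|$. By the gradient bound, $|h|\ge m/2$ on a ball of radius $m/C$. By the Bishop--Gromov inequality and the diameter bound, this ball has measure at least $cm^n$ with respect to our probability measure. So $m^{n+2}\le C\|h\|^2\le Ca_j^2$. Set $\theta=2/(n+2)$. Both $m_{j+1}$ and the jump $\varepsilon_{j+1}$ are at most $Cm$, and hence
\begin{equation}\label{equ:decay}
m_{j+1}+\varepsilon_{j+1}\le C\varepsilon^\theta e^{-c\theta j/2}.
\end{equation}
The constants do not depend on $j$. If $\varepsilon$ is small enough, then $m_{j+1}\le\sigma$ and the jumps up to time $j+1$ have sum at most $1$. This closes the induction, so the flow is immortal.

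\emph{Step 4: the conclusions.} Let $\hat g(\tau)$ be the solution of \eqref{equ:NRF} starting at $g_0$. Apply Proposition \ref{prop:short} on $[j,j+2]$ with background $\Phi_{\tau-j}\,\bar g(j)$. For $\tau\in[j+1,j+2]$ we obtain diffeomorphisms $\varphi_\tau$ with
\begin{equation}\label{equ:Ck}
\big|\nabla^k\big(\varphi_\tau^*\hat g(\tau)-\Phi_{\tau-j}\,\bar g(j)\big)\big|\le C_k\,m_j .
\end{equation}
For $\tau\le1$, the same proposition gives $|\Rm_{\hat g}|\le C/\tau$. After undoing the normalisation, these estimates and Proposition \ref{prop:broken} give the curvature and diameter bounds.

By Lemma \ref{lemma:convex}, the distance $d(\bar g(\tau),\Phi_\tau\bar g_0)$ is at most the sum of the jumps, which is at most $C\varepsilon^\theta$. Together with $|h|\le Cm_j$ on $[j,j+1)$, this gives the uniform estimate in Theorem \ref{thm:B}.

By \eqref{equ:decay}, Proposition \ref{prop:shadow} applies to $\bar g$. All covariant derivatives of a left-invariant tensor are bounded by multiples of its norm, since $\mu$ is bounded. So \eqref{equ:Ck}, \eqref{equ:tail} and Proposition \ref{prop:shadow}(b) give quasi-convergence. Likewise, Proposition \ref{prop:shadow}(a) gives convergence of the lifted metrics to the solvsoliton $\mu_\infty$, for any base points. This soliton depends only on $\sS$, and hence only on $\Gamma$.
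\end{proof}

\section{Collapsed initial metrics}

In this section we deduce Theorem \ref{thm:A} and Corollary \ref{coro:C}. We first record the results on invariant metrics that we need.

\subsection{Invariant metrics}
The following is the fibration theorem of Gromov, Ruh and Fukaya \cite{Gro78,Ruh82,Fuk89}, with the invariant metric of Cheeger--Fukaya--Gromov \cite[\S\S2--4]{CFG92}.

\begin{theorem}\label{thm:CFG}
Let $(M_i^n,g_i)$ be closed manifolds with $|\nabla^k\Rm|\le A_k$ for all $k$, converging in the Gromov--Hausdorff sense to $Y$, a point or a circle. For large $i$, there is a fibre bundle $M_i\to Y$ with affine structure group, whose fibres are infranilmanifolds modelled on a simply-connected nilpotent group $\sN_i$. Their diameters tend to zero, and their holonomy groups $\sF_i$ have order bounded in terms of $n$. There are metrics $g_i'$ on $M_i$, whose lifts to the universal cover are invariant under left translation by $\sN_i$, such that $g_i-g_i'\to0$ in every $C^k$-norm.
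\end{theorem}

Suppose that $Y$ is a circle, and drop the index $i$. Horizontal transport identifies the lift of an invariant metric with
\[
(\RR\times\sN,\ ds^2+h_s),
\]
where each $h_s$ is left-invariant. The shape operator $L$ of the fibres is given by $\partial_sh_s=2h_s(L\cdot,\cdot)$, and its covariant derivative is $\nabla L=\partial_sL$. Let $\ell$ be the length of the base. The deck group is generated by the fundamental group of the fibre, which lies in $\sN\rtimes\sF$, and by a map
\begin{equation}\label{equ:deck}
\gamma(s,x)=(s+\ell,\ \mathsf n_0\,\psi(x)),\qquad \mathsf n_0\in\sN,\quad\psi\in\Aut(\sN).
\end{equation}
The quotient $(\RR\times\sN)/\langle\gamma\rangle$ is a twisted principal $\sN$-bundle over $S^1$ in the sense of \cite{Woo26}. The Ricci flow preserves invariance, by uniqueness \cite{CZ06}.

\begin{theorem}[{\cite[Thm.~A, Prop.~4.4, Lem.~5.3]{Woo26}}]\label{thm:Wood}
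The Ricci flow of such an invariant metric is immortal, with $|\Rm|\le C(n)/t$ and $|L|^2\le1/(2t)$. Along the normalised flow \eqref{equ:NRF}, the Gindi--Streets functional $\mathcal I=\int_0^\ell(|L|^2+\frac12)\,ds$ of \cite{GS23} satisfies
\[
\frac{d\mathcal I}{d\tau}\le-\int_0^\ell\Big(\big(|L|^2-\tfrac12\big)^2+2|\nabla L|^2\Big)\,ds .
\]
\end{theorem}

\subsection{Approximation by homogeneous metrics}
The next lemma shows that an invariant metric for which the last integral is small is close to a homogeneous metric on the same manifold. It is here that we use the integrality of the monodromy.

\begin{lemma}\label{lemma:approx}
Let $g_i'$ be invariant metrics on bundles $M_i^n\to S^1$ as above. Suppose that the curvatures and the orders of $\sF_i$ are uniformly bounded, that the fibre diameters tend to zero, that $\ell_i\to\ell\in(0,\infty)$, and that
\[
\int_0^{\ell_i}\Big(\big(|L_i|^2-\tfrac12\big)^2+|\nabla L_i|^2\Big)\,ds\to0 .
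\]
Then, along a subsequence, $M_i=\Gamma_i\backslash\sS_i$ carries a $\Lambda$-controlled homogeneous metric $\bar g_i$, with $\Lambda$ independent of $i$, such that $\sup|g_i'-\bar g_i|\to0$.
\end{lemma}

\begin{proof}
Identify $(\fn_i,h_{i,0})$ with Euclidean $\RR^{n-1}$. The oscillation of $|L_i|$ is at most $\int|\nabla L_i|\,ds$, so $|L_i|^2\to\frac12$ uniformly. In particular, the metrics $h_{i,s}$ with $s\in[0,\ell_i]$ are uniformly equivalent. After passing to a subsequence, we have, uniformly on $[0,\ell_i]$,
\[
L_i(s)\to L,\qquad h_{i,s}\to\langle e^{sL}\cdot,e^{sL}\cdot\rangle,
\]
where $L$ is a constant symmetric matrix with $|L|^2=\frac12$.

Let $P_i=(d\psi_i)^{-1}\in\Aut(\fn_i)$, with $\psi_i$ as in \eqref{equ:deck}. Since $\gamma_i$ is an isometry,
\[
h_{i,s+\ell_i}=h_{i,s}(P_i\cdot,P_i\cdot),\qquad L_i(\ell_i)=P_i^{-1}L_i(0)P_i .
\]
So we may assume that $P_i\to P$, where $P^{\mathsf T}P=e^{2\ell L}$ and $P$ commutes with $L$. Thus $P=Oe^{\ell L}$ for an orthogonal matrix $O$ commuting with $L$.

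Conjugation by $\gamma_i$ preserves the lattice $\Gamma_i\cap\sN_i$. Its differential is $\operatorname{Ad}(\mathsf n_0)P_i^{-1}$, which induces the same maps as $P_i^{-1}$ on the quotients of the lower central series. Hence $P_i$ has determinant $\pm1$ and an integral characteristic polynomial. Since $P_i$ converges, this polynomial is the same for all large $i$.

Write the real Jordan decomposition as $P_i=O_ie^{\ell_iA_i}$. Here $O_i$ is the elliptic part, and $e^{\ell_iA_i}$ is the product of the hyperbolic and unipotent parts, so that $A_i$ has real eigenvalues. As $\Aut(\fn_i)$ is algebraic, $O_i$ is an automorphism and $A_i$ is a derivation, and they commute. The matrices $O_i$ and $\ell_iA_i$ and the spectral projections of $O_i$ are polynomials in $P_i$ whose coefficients depend only on the characteristic polynomial. Consequently,
\[
A_i\to L,\qquad \sup_{m\in\ZZ}|O_i^m-O^m|\to0 .
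\]
The map $P_i$ normalises the finite group $\sF_i$, so some power of $P_i$ centralises it. It follows that $A_i$ commutes with $\sF_i$ and that $O_i$ normalises it.

Average $h_{i,0}$ over the closure of $\langle O_i\rangle$. The result is an inner product $k_i$ that converges to the Euclidean one and is invariant under $O_i$ and $\sF_i$. Define
\[
\bar g_i=ds^2+k_i(e^{sA_i}\cdot,e^{sA_i}\cdot).
\]
This metric is invariant under $\Gamma_i$, and $\sup|g_i'-\bar g_i|\to0$. It is also invariant under $\sN_i$ and under the maps $(s,x)\mapsto(s+r,e^{-rA_i}x)$. These generate a simply transitive completely solvable group $\sS_i$. By \eqref{equ:deck}, we have $\Gamma_i\subset\sS_i\rtimes\sK_i$, where $\sK_i$ is the closure of $\langle O_i,\sF_i\rangle$. So $\bar g_i$ is homogeneous.

It remains to check Definition \ref{def:controlled}. The Killing form satisfies $B(\partial_s,\partial_s)=\tr A_i^2\to\frac12$. Hence $\sN_i$ is the nilradical of $\sS_i$, and (ii) holds. The bracket of $\fn_i$ is bounded, because its square norm is $-4$ times the scalar curvature of the fibre, which is bounded by the Gauss equation. The leaves are covers of bounded degree of the fibres. This gives (i), and with it \eqref{equ:leaf}.

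For (iii), note that $\Pi h$ is a function of $s$ with values in the $\sF_i$-invariant tensors. It satisfies $\Pi h(s+\ell_i)=O_i^{-1}\cdot\Pi h(s)$. The eigenvalues of $O_i$ do not depend on $i$. So the nonzero frequencies in the Fourier series of $\Pi h$ are bounded away from zero, and the term of frequency zero is $\av h$. Therefore
\[
\|\Pi h-\av h\|\le C\|\partial_s\Pi h\|\le C\|Dh\| .
\]
Together with \eqref{equ:leaf}, this proves (iii).
\end{proof}

\subsection{Quasi-convergence}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The conclusions are unaffected by rescaling and by restarting the flow at a later time. Suppose that the theorem fails for a sequence $(M_i,g_i)$ with $\varepsilon_i\to0$. Run the Ricci flow for a short time that depends only on $n$. This changes the metrics by a bounded bi-Lipschitz factor and bounds all covariant derivatives of the curvature \cite{Shi89}. A subsequence then converges to a point or a circle $Y$. Let $g_i'$ be the metrics of Theorem \ref{thm:CFG}.

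First, suppose that $Y$ is a point. Then $M_i=\Gamma_i\backslash\sN_i$ and $g_i'$ is homogeneous. Its bracket satisfies $|\mu|^2=-4R\le C$. The only leaf covers $M_i$ with bounded degree, so it has bounded diameter. Condition (ii) of Definition \ref{def:controlled} is empty. Since $\Pi=\av$ in this case, (iii) is \eqref{equ:leaf}. So the metrics $g_i'$ are $\Lambda$-controlled with $\Lambda$ independent of $i$. Theorem \ref{thm:precise-B} applies to $g_i$ for large $i$, which is a contradiction. This proves the theorem for $\ell_0=0$.

Next, suppose that $Y$ is a circle. Let $g_i(\tau)$ and $g_i'(\tau)$ solve \eqref{equ:NRF} with initial values $g_i$ and $g_i'$. By Theorem \ref{thm:Wood} and Shi's estimates, the curvature of $g_i'(\tau)$ and all its covariant derivatives are bounded, uniformly in $i$ and $\tau\ge0$. Fix $T$ and apply Proposition \ref{prop:short} repeatedly with background $g_i'(\tau)$. For large $i$, the flow $g_i(\tau)$ exists on $[0,T]$. Modulo diffeomorphisms, $g_i(\tau)-g_i'(\tau)\to0$ in $C^2$, uniformly for $\tau\in[1,T]$. The fibre diameters of $g_i'(\tau)$ also tend to zero on this interval. By a diagonal argument, these statements hold on intervals $[1,T_i]$ with $T_i\to\infty$.

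The values $\mathcal I(g_i'(1))$ are uniformly bounded, and $\ell\le2\mathcal I$. By Theorem \ref{thm:Wood}, there are times $\tau_i\in[1,T_i]$ at which the lengths $\ell_i$ are bounded and
\[
\int_0^{\ell_i}\Big(\big(|L_i|^2-\tfrac12\big)^2+2|\nabla L_i|^2\Big)\,ds\le\frac{C}{T_i-1}\to0 .
\]
Pass to a subsequence with $\ell_i\to\ell$.

If $\ell=0$, then the metrics $g_i(\tau_i)$ have bounded curvature and their diameters tend to zero. The case already proved gives a contradiction. If $\ell>0$, then Lemma \ref{lemma:approx} applies to $g_i'(\tau_i)$. Up to diffeomorphism, $g_i(\tau_i)$ is then $o(1)$-close in $C^0$ to a $\Lambda$-controlled homogeneous metric, with $\Lambda$ independent of $i$. Theorem \ref{thm:precise-B} gives a contradiction in this case too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:C}]
If the first alternative fails, then $\diam(M,g(t_k))/\sqrt{t_k}\to0$ along a sequence $t_k\to\infty$. By the type III bound, the metrics $t_k^{-1}g(t_k)$ have bounded curvature, and their diameters tend to zero. So the first case in the proof of Theorem \ref{thm:A} applies for large $k$, with a nilpotent model group. Then $\fn=\fs$, and Proposition \ref{prop:broken}(c) shows that the normalised diameter is $O(e^{-\delta\tau})$. Undoing the normalisation gives $\diam(M,g(t))=O(t^{1/2-\delta})$.
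\end{proof}

\end{document}
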